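\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ot}{\tilde O}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\algbox}[1]{\fbox{\parbox{0.96\textwidth}{#1}}}

\title{\textsc{Radial Penalties for List-Decodable Learning}\\
{\Large Mean Estimation with Optimal Error in Nearly-Linear Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study list-decodable mean estimation. The input is a set of $n$ points in $\R^d$, of which an unknown $\alpha$-fraction has covariance at most $\sigma^2I$ and the rest are arbitrary. The output is a list of $O(1/\alpha)$ vectors, one of which should be close to the mean of that fraction. The best possible error is $\Theta(\sigma/\sqrt\alpha)$. Earlier algorithms that attain it have time bounds of at least $nd/\alpha$. Diakonikolas, Kane, Kongsgaard, Li and Tian gave an $O(n^{1+\varepsilon}d)$-time algorithm with error $O(\sigma\log(1/\alpha)/\sqrt\alpha)$.

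We give an algorithm with error $O(\sigma/\sqrt\alpha)$ that runs in time $\Ot(nd)$ for every $\alpha$. In fact, its running time is nearly linear in the number of nonzero input entries plus the size of the output, and one list serves all large subsets of bounded covariance at once. Error, list size and sample size are optimal up to constants, and time is optimal up to logarithmic factors.

Our method adapts the balanced-cut algorithm of Orecchia and Vishnoi: embed the points by a smooth matrix function, and penalize those of large radius without deleting them. We analyze the process with a determinant potential, and we let old penalties expire.
\end{abstract}

\section{Introduction}

\subsection{List-Decodable Mean Estimation.}
Suppose that $\alpha n$ of the points $x_1,\dots,x_n\in\R^d$ are drawn from a distribution with mean $\mu$ and covariance at most $\sigma^2I$, and that an adversary supplies the others. When $\alpha\le1/2$, the adversary can plant shifted copies of the distribution, so no single estimate of $\mu$ can be reliable. The \textsc{List-Decodable Mean Estimation} problem asks for $O(1/\alpha)$ vectors, one of which is close to $\mu$.

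Learning with lists was proposed by Balcan, Blum and Vempala \cite{BBV}. Charikar, Steinhardt and Valiant \cite{CSV} gave the first polynomial-time algorithm for this problem and applied it to mixture models and to semirandom graphs. The benchmark is error $O(\sigma/\sqrt\alpha)$ from $n=\Theta(d/\alpha)$ points. Diakonikolas, Kane and Stewart \cite{DKS} showed that this error cannot be improved.

Much of the later work concerns running time. Cherapanamjeri, Mohanty and Yau \cite{CMY} reached the optimal error in time $\Ot(nd\cdot\poly(1/\alpha))$. Diakonikolas, Kane, Kongsgaard, Li and Tian \cite{DKKLT1} reduced this to $\Ot(nd/\alpha+1/\alpha^6)$, or to $\Ot(nd/\alpha)$ with an extra factor $\sqrt{\log(1/\alpha)}$ in the error. The term $nd/\alpha$ is the cost of computing $1/\alpha$ principal components. The same authors later avoided that computation.

\begin{theorem}[\cite{DKKLT2}]\label{thm:prior}
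For every fixed $\varepsilon>0$, \textsc{List-Decodable Mean Estimation} with $n=\Theta(d/\alpha)$ can be solved with high probability in time $O(n^{1+\varepsilon}d)$ and with error $O(\sigma\log(1/\alpha)/\sqrt\alpha)$.
\end{theorem}

\noindent
Both losses in Theorem \ref{thm:prior} arise from recursively splitting the data into overlapping parts. Less overlap saves time, but adds logarithmic factors to the error. These results leave open whether the optimal error can be reached in nearly-linear time. To our knowledge, it was not known even in time $O(n^{1+\varepsilon}d)$.

\subsection{Our Contribution}
We answer this question with an algorithm called \textsc{ListMean}. For $S\subseteq[n]$, write
\[
\mu_S=\frac1{|S|}\sum_{i\in S}x_i,\qquad
\Cov(S)=\frac1{|S|}\sum_{i\in S}(x_i-\mu_S)(x_i-\mu_S)^T .
\]
Let $m$ be $n$ plus the total number of nonzero coordinates of the points, so that $m\le 2nd$.

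\begin{theorem}[Main Theorem]\label{thm:main}
Given $x_1,\dots,x_n\in\R^d$, $\alpha\in[1/n,1]$ and $\sigma>0$, \textsc{ListMean} runs in time $\Ot(m+d/\alpha)\le\Ot(nd)$ and outputs a list $L$ of at most $64/\alpha$ vectors. With high probability, every $S\subseteq[n]$ with $|S|\ge\alpha n$ and $\Cov(S)\preceq\sigma^2I$ satisfies
\[
\min_{z\in L}\norm{z-\mu_S}\le O\big(\sigma\sqrt{n/|S|}\big)\le O(\sigma/\sqrt\alpha).
\]
\end{theorem}

\noindent
The term $d/\alpha$ is the time needed to write down the list. The theorem makes no distributional assumption and no assumption relating $n$ to $d$. It implies the following answer to the statistical problem, proved in Section \ref{app:cor}.

\begin{corollary}\label{cor:iid}
Let $n\ge d/\alpha$. Suppose that $\alpha n$ of the points are independent samples from a distribution with mean $\mu$ and covariance at most $\sigma^2I$. The other points are arbitrary and may depend on the samples. In time $\Ot(m)$ one can compute $O(1/\alpha)$ vectors, one of which is within $O(\sigma/\sqrt\alpha)$ of $\mu$, with failure probability $e^{-\Omega(\alpha n)}+1/\poly(nd)$.
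\end{corollary}

\subsection{Clustering and Community Recovery.}
A principal use of Theorem \ref{thm:prior} is to cluster mixtures quickly, at a separation that exceeds $\sigma/\sqrt\alpha$ by logarithmic factors \cite{DKKLT2}. Separation of order $\sigma/\sqrt\alpha$ is optimal for components of bounded covariance, and is achievable in polynomial time \cite{DKLP}. Theorem \ref{thm:main} achieves it in nearly-linear time whenever $1/\alpha\le d$.

\begin{corollary}\label{cor:cluster}
There is an absolute constant $C_1$ for which the following holds. Let $n\ge d/\alpha$ and $\varepsilon\in(0,1/10]$. Suppose that all but $\varepsilon\alpha n$ of the points belong to disjoint sets $S_1,\dots,S_K$ with $|S_l|\ge\alpha n$ and $\Cov(S_l)\preceq\sigma^2I$, whose means are at pairwise distance at least $C_1\sigma/\sqrt{\varepsilon\alpha}$. Given $\alpha,\sigma,\varepsilon$, in time $\Ot(nd+n/\alpha)$ one can compute, with high probability, disjoint sets $T_1,\dots,T_K$ with $|T_l\triangle S_l|\le3\varepsilon|S_l|$ for all $l$, after relabeling.
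\end{corollary}

The dependence on $m$, as opposed to $nd$, matters when the points are rows of an adjacency matrix. The next model and its reduction to mean estimation are from \cite{CSV}; see also \cite{CMY}. Our contribution to it is the running time.

\begin{corollary}\label{cor:graph}
Let $G=([n],E)$ be a directed graph with a hidden set $S$ of $\alpha n$ vertices, and let $0\le b<a\le n$. For $i\in S$, each arc $(i,j)$ is present independently, with probability $a/n$ if $j\in S$ and $b/n$ otherwise. Arcs leaving the other vertices are arbitrary. Given $\alpha,a,b$, in time $\Ot(|E|+n/\alpha)$ one can compute $O(1/\alpha)$ sets, one of which differs from $S$ in $O\big(an/(\alpha^2(a-b)^2)\big)$ vertices. The failure probability is $e^{-\Omega(\alpha n)}+1/\poly(n)$.
\end{corollary}

\subsection{Overview of Techniques}
In this overview, $\sigma=1$ and $k=1/\alpha$, and a cluster is a set of about $n/k$ points with covariance at most $I$.

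\paragraph{Spectral Approach.}
Suppose that the covariance of the whole data set has only $O(k)$ eigenvalues above a large constant. Center the data and project it onto the corresponding eigenvectors. The mean of a cluster moves by $O(\sqrt k)$, and most of its points land within $O(\sqrt k)$ of that mean. So the projections of $O(k)$ random points form a good list. The SIFT algorithm of \cite{DKKLT1} reaches this situation by repeatedly whitening the top $O(k)$ eigenspace and down-weighting the points that are long in it. Both the filtering and the final projection cost about $k$ passes over the data.

\paragraph{Multifilter Approach.}
The algorithm behind Theorem \ref{thm:prior} looks at one direction at a time. It either discards points that are extreme in that direction, or splits the data into two overlapping parts and recurses. Its losses accumulate along the recursion.

\paragraph{Our Approach.}
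Orecchia and Vishnoi \cite{OV} met a similar choice in the \textsc{Balanced Separator} problem. Recursive eigenvector computation was accurate but slow, while the fast algorithms lost logarithmic factors. Working in the framework of Arora and Kale \cite{AK}, they used a sketched matrix exponential to embed the vertices along many eigenvectors at once. Their oracle sweeps over the radii of this embedding, and the vertices it finds are penalized but stay in the graph. Averaging over the rounds then yields a statement about every sparse cut.

We carry this plan over to clusters. A matrix exponential concentrates on the extreme eigenvalue, whereas we must tolerate $O(k)$ large ones. If $M$ is the regularized second-moment matrix of the weighted data, we therefore use
\[
X=\frac{(M/4)^p}{I+(M/4)^p},\qquad p=O(\log nd).
\]
This is a smooth substitute for the projection onto the eigenvalues above $4$. It is related to the capped matrix weights of \cite{WK} and the Ky Fan norm methods of \cite{CMY,DKKLT1}, but it can be applied to a vector without computing any eigenvector.

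\paragraph{The Penalty Framework.}
Each point has an integer penalty, which determines its weight. In each round, the penalty rises by one if the point has large radius. Otherwise it falls by one, unless it is already zero. The potential $\ln\det(I+(M/4)^p)$ shows that $\Tr X=O(k)$ in most of $O(\log^3nd)$ rounds. In such a round, only a small fraction of any cluster has large radius. If penalties were permanent, these fractions could add up and erase the cluster. Because they expire, a constant fraction of each cluster has full weight in at least half of the rounds.

Producing the list still requires projecting $\Ot(k)$ points. We first divide the data into cells of squared diameter $\Ot(n/k)$. Inside a cell, a uniform $\Ot(1/k)$-fraction of the points determines $M$ up to a constant factor. Each projection then reads only that fraction of the input.

\paragraph{Our Contribution.}
Scores derived from matrix weights were brought to robust mean estimation, with a minority of outliers, by Dong, Hopkins and Li \cite{DHL}. Whitened scores, the bound on them in Lemma \ref{lem:cluster}, coarse preliminary clustering, and rounding by projecting random data points all have counterparts in \cite{DKKLT1}. Reweighting rows to cap their leverage scores appears in \cite{CLMMPS}. What we add is the expiring-penalty process with its potential analysis, and the subsampled rounding that avoids the $k$ passes.

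\subsection{Rest of the Paper}
Section \ref{sec:notation} fixes notation. Section \ref{sec:form} introduces cells and roundable weights. Section \ref{sec:frame} states the algorithm and derives Theorem \ref{thm:main} from the guarantees of its subroutines. Section \ref{sec:pen} analyzes the penalty process. The appendix contains the remaining proofs. We have not optimized constants or logarithmic factors.

\section{Algorithm Statement and Main Theorems}

\subsection{Notation}\label{sec:notation}

\paragraph{Model.}
Let $N=100nd$. The notation $\Ot$ hides powers of $\log N$. ``With high probability'' means with probability $1-N^{-c}$, for any desired constant $c$. Arithmetic on reals, including the floor and elementary functions, has unit cost. We bound expected running times. A worst-case bound follows by restarting a run that exceeds twice the bound, at most $O(\log N)$ times.

\paragraph{Clusters and cores.}
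We rescale so that $\sigma=1$. Except in the proofs of Theorem \ref{thm:main} and its corollaries, we fix a real number $s\in[1,n]$ and put $k=n/s$. A \emph{cluster} is a set $S$ with $s\le|S|\le2s$ and $\Cov(S)\preceq I$. Thus
\begin{equation}\label{eq:scatter}
\sum_{i\in S}(x_i-\mu_S)(x_i-\mu_S)^T\preceq2sI .
\end{equation}
The \emph{core} of $S$ is $S^\circ=\{i\in S:\norm{x_i-\mu_S}\le2\sqrt s\}$.

\paragraph{Basic facts.}
The matrix $\Cov(S)$ has rank at most $2s$, and hence trace at most $2s$. Markov's inequality gives the first fact below. The second is the Johnson--Lindenstrauss lemma.

\begin{fact}\label{fct:core}
Every cluster satisfies $|S^\circ|\ge s/2$.
\end{fact}

\begin{fact}[\cite{Ach}]\label{fct:jl}
Fix $\poly(N)$ vectors. Let $\Pi$ have $h=O(\log N)$ rows and independent uniform $\pm1/\sqrt h$ entries. With high probability, $\Pi$ preserves the norms of these vectors and their pairwise distances up to factors $1\pm1/20$.
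\end{fact}

\noindent
We call $\Pi x$ a \emph{sketch} of $x$. Outside Section \ref{app:oracle} we use only that distances change by a factor of at most $2$.

\subsection{Matrix Formulation}\label{sec:form}
We first localize the data. The next lemma uses the shifted grids of Chan \cite{Chan} and is proved in Section \ref{app:cells}.

\begin{lemma}[Cells]\label{lem:cells}
In time $\Ot(m+d)$ one can compute $J=2h$ partitions of $[n]$ into \emph{cells} such that, with high probability:
\begin{enumerate}
\item the points of each cell have diameter at most $R=36h^{3/2}\sqrt s$;
\item for every cluster $S$, at least $J/2$ of the partitions have a cell containing $S^\circ$.
\end{enumerate}
\end{lemma}

\noindent
From now on we assume these two properties. A cell is \emph{large} if it has at least $s/2$ points. Each partition has at most $2k$ large cells, and a cell containing a core is large.

For a cell $U$, let $c$ be a point of $U$ with the fewest nonzero coordinates. Let $m_U$ be $|U|$ plus the number of nonzero coordinates of the vectors $x_i-c$, $i\in U$. By the choice of $c$, the values $m_U$ in one partition sum to at most $2m$. For weights $w\in(0,1]^U$, define
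\[
\lambda=5200\,n,\qquad u_i=\sqrt{w_i/\lambda}\,(x_i-c),\qquad M=I+\sum_{i\in U}u_iu_i^T .
\]
With $\beta=R^2/n=1296h^3/k$, we have
\begin{equation}\label{eq:bounds}
\norm{u_i}^2\le\beta,\qquad I\preceq M\preceq(1+R^2)I .
\end{equation}

We seek weights for which $M$ has few large eigenvalues but still accounts for the mean of a cluster. Let $C_0=5\cdot10^4$ and $\rho=10\sqrt{C_0k}$.

\begin{definition}[Roundable Weights]\label{def:round}
Let $S$ be a cluster with $S^\circ\subseteq U$. The weights $w$ are \emph{roundable for $S$} if
\begin{itemize}
\item at most $C_0k$ eigenvalues of $M$ are at least $4$, and
\item $(\mu_S-c)^TM^{-1}(\mu_S-c)\le C_0k$.
\end{itemize}
\end{definition}

\noindent
Roundable weights give a map that sends many points of $S$ close to $\mu_S$ and is cheap to evaluate. The procedure \textsc{Round} is described and analyzed in Section \ref{app:round}.

\begin{theorem}[Rounding Roundable Weights]\label{thm:round}
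In time $\Ot(|U|)$, \textsc{Round}$(U,w)$ chooses an implicitly represented random affine map $z:\R^d\to\R^d$ with the following properties.
\begin{enumerate}
\item With high probability, for every cluster $S$ for which $w$ is roundable, at least $s/4$ indices $i\in S^\circ$ satisfy $\norm{z(x_i)-\mu_S}\le\rho$.
\item For any fixed $i\in U$, a vector within distance $\rho$ of $z(x_i)$ can be computed with high probability in expected time $\Ot(d+m/k)$. The expectation includes the choice of $z$.
\end{enumerate}
\end{theorem}

\subsection{Penalty Framework}\label{sec:frame}

\paragraph{Radial Oracle.}
Let $p$ be the least even integer with $2^p\ge N$. Given weights $w$ on $U$, define
\[
X=(M/4)^p\big(I+(M/4)^p\big)^{-1},\qquad v_i=X^{1/2}M^{-1/2}u_i .
\]
The matrix $X$ commutes with $M$ and satisfies $0\preceq X\preceq I$. We call $\{v_i\}_{i\in U}$ the embedding of $w$. Its squared radii are $\norm{v_i}^2=u_i^TM^{-1}Xu_i$. Let $\theta=100/s$.

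\begin{definition}[Radial Cut]
A set $B\subseteq U$ is a \emph{radial cut} for $w$ if
\[
\{i:\norm{v_i}^2\ge2\theta\}\subseteq B\subseteq\{i:\norm{v_i}^2\ge\theta\}.
\]
\end{definition}

\paragraph{Algorithmic Scheme.}
The procedure \textsc{Penalize} appears in Figure \ref{fig:pen}. Its parameters are
\[
\eta=\frac1{10p},\qquad\Gamma=2+p\ln(1+R^2),\qquad T_0=\lceil32\Gamma\ln N\rceil,\qquad T=100T_0 .
\]
It discards the first $T_0$ rounds and reports those in the window $W=\{T_0,\dots,T_0+T-1\}$. There are $O(\log^3N)$ rounds in all.

\begin{figure}[htb]
\algbox{
\textbf{Input:} A cell $U$. Set $y_i^{(0)}=0$ for all $i\in U$.

For $t=0,1,\dots,T_0+T-1$:
\begin{itemize}
\item Let $w_i^{(t)}=(1+\eta)^{-y_i^{(t)}}$ and $B^{(t)}=\textsc{Oracle}(U,w^{(t)})$.
\item For $i\in B^{(t)}$, set $y_i^{(t+1)}=y_i^{(t)}+1$.
\item For $i\notin B^{(t)}$, set $y_i^{(t+1)}=\max\{y_i^{(t)}-1,0\}$.
\end{itemize}
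\textbf{Output:} The weights $w^{(t)}$ for $t\in W$.}
\caption{\textsc{Penalize}}\label{fig:pen}
\end{figure}

\begin{theorem}[Main Theorem on \textsc{Penalize}]\label{thm:pen}
Suppose that each $B^{(t)}$ is a radial cut for $w^{(t)}$. Then, for every cluster $S$ with $S^\circ\subseteq U$, the weights $w^{(t)}$ are roundable for $S$ in at least half of the rounds $t\in W$.
\end{theorem}

\paragraph{Approximate Computation.}
We never form $M$ or $X$. A radial cut depends only on approximate radii, and these can be read from a sketch of the embedding. Section \ref{app:oracle} proves the following.

\begin{lemma}[Approximate Computation]\label{lem:oracle}
\textsc{Oracle}$(U,w)$ runs in expected time $\Ot(m_U+d)$ and returns a radial cut for $w$ with high probability.
\end{lemma}

\begin{figure}[htb]
\algbox{
\textbf{Input:} Points $x_1,\dots,x_n$, scaled so that $\sigma=1$, and $\alpha\in[1/n,1]$.

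For each $s\in\{\alpha n,2\alpha n,4\alpha n,\dots\}$ with $s\le n$, let $k=n/s$ and do the following.
\begin{enumerate}
\item Compute the $J$ partitions of Lemma \ref{lem:cells}.
\item If $R^2\le k$, start with all points unmarked and scan the cells of all partitions. Whenever a cell has at least $s/2$ unmarked points, output one of its points and mark the whole cell. Then skip Steps 3--5.
\item Run \textsc{Penalize}$(U)$ on each large cell $U$, and \textsc{Round}$(U,w^{(t)})$ for each $t\in W$. For $(j,t,i)\in[J]\times W\times[n]$, let $Z(j,t,i)$ denote the image of $x_i$ under the map chosen for round $t$ and the cell of $i$ in partition $j$. If that cell is not large, let $Z(j,t,i)=x_i$.
\item Draw $Q=\Theta(k\log N)$ independent uniform triples. Evaluate $Z$ on each of them to accuracy $\rho$. Call the results \emph{candidates}, and compute fresh sketches of them.
\item Start with all candidates unmarked and scan them. Whenever at least $Q/(32k)$ unmarked candidates are within sketch distance $16\rho$ of the current one, output the current one and mark those candidates.
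\end{enumerate}}
\caption{The \textsc{ListMean} Algorithm}\label{fig:alg}
\end{figure}

\paragraph{Proof of Main Theorem.}
The full algorithm is in Figure \ref{fig:alg}. Different clusters may need different rounds, so it pools all rounds before selecting the list.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every set $S$ in the theorem is a cluster for some scale $s$ used by the algorithm, and at that scale $k\le2n/|S|$. We show that each scale outputs at most $32k$ vectors in expected time $\Ot(m+dk)$, and that one of them is within $O(\sqrt k)$ of the mean of any cluster. The theorem follows because the values of $k$ sum to at most $2/\alpha$. There are $\poly(N)$ calls to randomized subroutines, each with fresh randomness, so in proving correctness we may assume that all of them succeed.

\emph{Case 1: $R^2\le k$.} Each output marks at least $s/2$ new points, so there are at most $2k$ outputs. Let $S$ be a cluster, and consider the moment when a cell containing $S^\circ$ is scanned. Since $|S^\circ|\ge s/2$, either this cell gets marked or a point of $S^\circ$ is already marked. Every marked point is within $R$ of an output. The error is therefore at most $R+2\sqrt s\le2\sqrt k$. The time is $\Ot(m+d+dk)$.

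\emph{Case 2: $R^2>k$.} Each output marks at least $Q/(32k)$ new candidates, so there are at most $32k$ outputs. Let $S$ be a cluster. By Lemma \ref{lem:cells} and Theorems \ref{thm:pen} and \ref{thm:round}, the fraction of triples with $\norm{Z(j,t,i)-\mu_S}\le\rho$ is at least
\[
\frac12\cdot\frac12\cdot\frac{s}{4n}=\frac1{16k}.
\]
Consider the at most $JTn$ balls of radius $2\rho$ centered at values of $Z$. By the Chernoff bound, with high probability each such ball that contains the values of a $1/(16k)$-fraction of the triples receives at least $Q/(32k)$ of the draws. This event does not refer to $S$. Apply it to a ball whose center is within $\rho$ of $\mu_S$. Allowing for evaluation error, we get a set $D$ of at least $Q/(32k)$ candidates within $4\rho$ of $\mu_S$.

The members of $D$ are at pairwise sketch distance at most $16\rho$. When one of them is scanned, either it is output or a member of $D$ is already marked. A marked candidate is within distance $32\rho$ of an output. Hence the error is at most $36\rho=O(\sqrt k)$.

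By Lemma \ref{lem:oracle}, Step 3 costs $\Ot(m_U+d)$ for each large cell, and so $\Ot(m+dk)$ in total. Step 4 costs $Q\cdot\Ot(d+m/k)=\Ot(dk+m)$. Step 5 costs $\Ot(k^2+dk)$, and in the present case $k^2<kR^2=1296h^3n$.
\end{proof}

\section{Proof of Main Theorem on \textsc{Penalize}}\label{sec:pen}

\subsection{Preliminaries}
For $M\succ0$, define the potential
\[
\Psi(M)=\ln\det\big(I+(M/4)^p\big).
\]
It is nonnegative and increasing in each eigenvalue, so $M'\preceq M$ implies $\Psi(M')\le\Psi(M)$. The following inequality plays the role that the Golden--Thompson inequality plays for matrix exponentials.

\begin{fact}[Araki \cite{Araki}]\label{fct:araki}
For $A,D\succ0$ and $p\ge1$, the logarithms of the eigenvalues of $(A^{1/2}DA^{1/2})^p$ are majorized by those of $A^{p/2}D^pA^{p/2}$. Since $x\mapsto\ln(1+e^x)$ is convex, it follows that
\[
\ln\det\big(I+(A^{1/2}DA^{1/2})^p\big)\le\ln\det\big(I+A^{p/2}D^pA^{p/2}\big).
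\]
\end{fact}

The first lemma says that the potential falls whenever $\Tr X$ is much larger than $k$, even though some weights increase.

\begin{lemma}\label{lem:step}
Let $w'$ be obtained from $w$ by one round of \textsc{Penalize} with a radial cut $B$. Let $M'$ and $M$ be the corresponding matrices. Then
\[
\Psi(M')\le\Psi(M)-\frac{\Tr X-1300k}{32}.
\]
\end{lemma}

\begin{proof}
Put
\[
E_1=\sum_{i\in B}M^{-1/2}u_iu_i^TM^{-1/2},\qquad E_0=\sum_{i\in U\setminus B}M^{-1/2}u_iu_i^TM^{-1/2}.
\]
Both are positive semidefinite, and $E_0+E_1\preceq I$. Weights in $B$ are divided by $1+\eta$, and the others are multiplied by at most $1+\eta$. Hence
\[
M'\preceq M^{1/2}(I+H)M^{1/2},\qquad\text{where}\quad H=\eta E_0-\frac{\eta}{1+\eta}E_1 .
\]
We have $\norm{pH}\le1/10$ and $pH\preceq\frac1{10}E_0-\frac1{11}E_1$. Symmetric matrices satisfy $(A-D)^2\preceq2A^2+2D^2$, and $E_0^2\preceq E_0$, $E_1^2\preceq E_1$. Thus $p^2H^2\preceq\frac1{50}(E_0+E_1)$. Using $(1+x)^p\le e^{px}\le1+px+(px)^2$ for $|px|\le1$, we obtain
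\[
(I+H)^p\preceq I+pH+p^2H^2\preceq I+Y,\qquad\text{where}\quad Y=\tfrac18E_0-\tfrac1{16}E_1 .
\]
Let $A=M/4$. Apply the monotonicity of $\Psi$, then Fact \ref{fct:araki} with $D=I+H$, and then the monotonicity and concavity of $\ln\det$:
\begin{align*}
\Psi(M')&\le\ln\det\big(I+A^p+A^{p/2}YA^{p/2}\big)\\
&\le\Psi(M)+\Tr\big((I+A^p)^{-1}A^{p/2}YA^{p/2}\big)=\Psi(M)+\Tr(XY).
\end{align*}
By the definition of the embedding,
\[
\Tr(XY)=\frac3{16}\sum_{i\in U\setminus B}\norm{v_i}^2-\frac1{16}\sum_{i\in U}\norm{v_i}^2 .
\]
The first sum is at most $2\theta n=200k$, because $B$ is a radial cut. The second sum equals $\Tr((I-M^{-1})X)$. The eigenvalues of $M$ below $2$ contribute at most $d2^{-p}\le1$ to $\Tr X$. On the remaining eigenvectors, $I-M^{-1}$ is at least $1/2$. So the second sum is at least $(\Tr X-1)/2$. Therefore $\Tr(XY)\le(1200k+1-\Tr X)/32$, and the lemma follows from $k\ge1$.
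\end{proof}

The second lemma says that a cluster carries little of the total squared radius, whatever the weights are.

\begin{lemma}\label{lem:cluster}
For every $w\in(0,1]^U$ and every cluster $S$ with $S^\circ\subseteq U$,
\[
\sum_{i\in S^\circ}\norm{v_i}^2\le1+\frac{\Tr X}{2600k}.
\]
\end{lemma}

\begin{proof}
Let $\omega=\sum_{i\in S^\circ}w_i$, let $\bar x=\omega^{-1}\sum_{i\in S^\circ}w_ix_i$, and let $\bar u=\sqrt{\omega/\lambda}\,(\bar x-c)$. Then
\[
\sum_{i\in S^\circ}u_iu_i^T=\bar u\bar u^T+\Sigma,\qquad\text{where}\quad
\Sigma=\frac1\lambda\sum_{i\in S^\circ}w_i(x_i-\bar x)(x_i-\bar x)^T .
\]
In particular $\bar u\bar u^T\preceq M$, which gives $\bar u^TM^{-1}X\bar u\le\bar u^TM^{-1}\bar u\le1$. Replacing $\bar x$ by $\mu_S$ can only increase $\Sigma$ in the semidefinite order. Since $w_i\le1$, \eqref{eq:scatter} yields $\Sigma\preceq(2s/\lambda)I=I/(2600k)$. Finally $0\preceq M^{-1}X\preceq X$, so $\Tr(M^{-1}X\Sigma)\le\Tr X/(2600k)$.
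\end{proof}

\subsection{Proof of Theorem \ref{thm:pen}}
\begin{proof}
Let $\Psi_t$ and $r_t$ be the values of $\Psi(M)$ and $\Tr X$ for the penalties $y^{(t)}$. Let $r_*=1300k$.

\emph{Step 1: the trace is small on average.}
For $x\ge0$, the inequality $\ln(1+x)\le x$ rearranges to
\[
\ln(1+x)\le\big(1+\ln(1+x)\big)\frac{x}{1+x}.
\]
If $x$ is an eigenvalue of $(M/4)^p$, then $1+\ln(1+x)\le\Gamma$ by \eqref{eq:bounds}. Summing over the eigenvalues gives $\Psi_t\le\Gamma r_t\le\Gamma d$. Lemma \ref{lem:step} now implies
\[
\Psi_{t+1}-\Gamma r_*\le\Big(1-\frac1{32\Gamma}\Big)(\Psi_t-\Gamma r_*).
\]
By the choice of $T_0$, we get $\Psi_{T_0}\le\Gamma r_*+\Gamma d/N\le2\Gamma r_*$. Sum Lemma \ref{lem:step} over the window, and use $\Psi\ge0$ and $T\ge64\Gamma$:
\begin{equation}\label{eq:avg}
\frac1T\sum_{t\in W}r_t\le r_*+\frac{32\Psi_{T_0}}{T}\le2r_*=2600k .
\end{equation}

\emph{Step 2: few core points carry a penalty on average.}
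Fix a cluster $S$ with $S^\circ\subseteq U$. Each point of $B^{(t)}$ has squared radius at least $\theta$. By Lemma \ref{lem:cluster} and \eqref{eq:avg},
\[
\frac1T\sum_{t\in W}|B^{(t)}\cap S^\circ|\le\frac2\theta=\frac s{50}.
\]
Let $e_i$ be the number of rounds $t\in W$ with $i\in B^{(t)}$. In a round with $y_i^{(t)}>0$, the penalty of $i$ either rises or falls. Within the window it rises $e_i$ times. It falls at most $e_i+T_0$ times, since it starts at most $T_0$ and stays nonnegative. So $y_i^{(t)}>0$ in at most $2e_i+T_0$ rounds of $W$. Summing over $S^\circ$, which has at most $2s$ points, gives
\begin{equation}\label{eq:pen}
\frac1T\sum_{t\in W}\big|\{i\in S^\circ:y_i^{(t)}>0\}\big|\le\frac{2s}{50}+\frac{2sT_0}{T}=\frac{3s}{50}.
\end{equation}

\emph{Step 3: half of the rounds are roundable.}
By \eqref{eq:avg} and Markov's inequality, $r_t>10400k$ in at most a quarter of the rounds of $W$. By \eqref{eq:pen}, more than $s/4$ core points carry a penalty in at most a $12/50$-fraction of the rounds. Consider a round in which neither happens.

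Each eigenvalue of $M$ that is at least $4$ contributes at least $1/2$ to $r_t$. There are therefore at most $20800k\le C_0k$ such eigenvalues.

By Fact \ref{fct:core}, the set $S'$ of core points of weight $1$ has size at least $s/4$. For each $i$,
\[
(\mu_S-c)(\mu_S-c)^T\preceq2(x_i-c)(x_i-c)^T+2(x_i-\mu_S)(x_i-\mu_S)^T .
\]
Sum this over $S'$, divide by $\lambda$, and apply \eqref{eq:scatter}:
\[
\frac{|S'|}{\lambda}(\mu_S-c)(\mu_S-c)^T\preceq2(M-I)+\frac{4s}{\lambda}I\preceq2M .
\]
Thus $(\mu_S-c)^TM^{-1}(\mu_S-c)\le2\lambda/|S'|\le41600k\le C_0k$. Both conditions of Definition \ref{def:round} hold.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ach} D.~Achlioptas. Database-friendly random projections: Johnson--Lindenstrauss with binary coins. \emph{J. Comput. Syst. Sci.} 66, 2003.
\bibitem{Araki} H.~Araki. On an inequality of Lieb and Thirring. \emph{Lett. Math. Phys.} 19, 1990.
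\bibitem{AK} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{STOC}, 2007.
\bibitem{BBV} M.-F.~Balcan, A.~Blum and S.~Vempala. A discriminative framework for clustering via similarity functions. \emph{STOC}, 2008.
\bibitem{Chan} T.~M.~Chan. Approximate nearest neighbor queries revisited. \emph{Discrete Comput. Geom.} 20, 1998.
\bibitem{CSV} M.~Charikar, J.~Steinhardt and G.~Valiant. Learning from untrusted data. \emph{STOC}, 2017.
\bibitem{CMY} Y.~Cherapanamjeri, S.~Mohanty and M.~Yau. List decodable mean estimation in nearly linear time. \emph{FOCS}, 2020.
\bibitem{CLMMPS} M.~B.~Cohen, Y.~T.~Lee, C.~Musco, C.~Musco, R.~Peng and A.~Sidford. Uniform sampling for matrix approximation. \emph{ITCS}, 2015.
\bibitem{DKKLT1} I.~Diakonikolas, D.~M.~Kane, D.~Kongsgaard, J.~Li and K.~Tian. List-decodable mean estimation in nearly-PCA time. \emph{NeurIPS}, 2021.
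\bibitem{DKKLT2} I.~Diakonikolas, D.~M.~Kane, D.~Kongsgaard, J.~Li and K.~Tian. Clustering mixture models in almost-linear time via list-decodable mean estimation. \emph{STOC}, 2022.
\bibitem{DKLP} I.~Diakonikolas, D.~M.~Kane, J.~C.~H.~Lee and T.~Pittas. Clustering mixtures of bounded covariance distributions under optimal separation. \emph{SODA}, 2025.
\bibitem{DKS} I.~Diakonikolas, D.~M.~Kane and A.~Stewart. List-decodable robust mean estimation and learning mixtures of spherical Gaussians. \emph{STOC}, 2018.
\bibitem{DHL} Y.~Dong, S.~B.~Hopkins and J.~Li. Quantum entropy scoring for fast robust mean estimation and improved outlier detection. \emph{NeurIPS}, 2019.
\bibitem{LL} D.~Leventhal and A.~S.~Lewis. Randomized methods for linear constraints: convergence rates and conditioning. \emph{Math. Oper. Res.} 35, 2010.
\bibitem{OV} L.~Orecchia and N.~K.~Vishnoi. Towards an SDP-based approach to spectral methods: a nearly-linear-time algorithm for graph partitioning and decomposition. \emph{SODA}, 2011. arXiv:1010.4108.
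\bibitem{Tref} L.~N.~Trefethen. \emph{Approximation Theory and Approximation Practice}. SIAM, 2013.
\bibitem{Tropp} J.~A.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\bibitem{WK} M.~K.~Warmuth and D.~Kuzmin. Randomized online PCA algorithms with regret bounds that are logarithmic in the dimension. \emph{J. Mach. Learn. Res.} 9, 2008.
\end{thebibliography}

\appendix
\section{Appendix}

\subsection{Proofs of the Corollaries}\label{app:cor}

\begin{fact}[{\cite[Proposition B.1]{CSV}}]\label{fct:csv}
Draw $t$ independent samples $x_i$ from a distribution on $\R^d$ with mean $\mu$ and covariance at most $\sigma^2I$. With probability $1-e^{-\Omega(t)}$, some set $S'$ of at least $t/2$ of them satisfies
\[
\frac1{|S'|}\sum_{i\in S'}(x_i-\mu)(x_i-\mu)^T\preceq\hat\sigma^2I,\qquad\hat\sigma^2=C\sigma^2(1+d/t),
\]
where $C$ is an absolute constant.
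\end{fact}

\noindent
The left side equals $\Cov(S')+(\mu_{S'}-\mu)(\mu_{S'}-\mu)^T$. Hence $\Cov(S')\preceq\hat\sigma^2I$ and $\norm{\mu_{S'}-\mu}\le\hat\sigma$. For $t=\alpha n$, running \textsc{ListMean} with parameters $\max\{\alpha/2,1/n\}$ and $\hat\sigma$ therefore gives a vector within $O(\hat\sigma/\sqrt\alpha)$ of $\mu$.

\begin{proof}[Proof of Corollary \ref{cor:iid}]
Here $t\ge d$, so $\hat\sigma=O(\sigma)$. Also $d/\alpha\le n\le m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
Let the points be the rows of the adjacency matrix, so $d=n$. The rows indexed by $S$ are independent and identically distributed, with covariance at most $(a/n)I$. Their mean $\mu$ equals $a/n$ on $S$ and $b/n$ elsewhere. Thus $\hat\sigma^2=O(a/(\alpha n))$, and some $z\in L$ has $\norm{z-\mu}^2=O(a/(\alpha^2n))$. For each $z\in L$, output the set of coordinates that exceed $(a+b)/(2n)$. Each misclassified vertex contributes at least $(a-b)^2/(4n^2)$ to $\norm{z-\mu}^2$.
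\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cluster}]
Take $\sigma=1$ and compute the list $L$. Let $C\ge1$ be an absolute constant such that $|L|\le C/\alpha$ and the error is at most $C/\sqrt\alpha$. Put $r=C/\sqrt{\varepsilon\alpha}$ and $C_1=200C$.

Let $P$ be the orthogonal projection onto the span of $L$, and let $\nu_l=P\mu_{S_l}$. Each $\nu_l$ is within $r$ of $\mu_{S_l}$ and within $r$ of a member of $L$. In particular, the $\nu_l$ are at least $198r$ apart. The average of $\norm{Px_i-\nu_l}^2$ over $S_l$ is at most $\Tr P\le C/\alpha$. So all but an $\varepsilon$-fraction of $S_l$ satisfies $\norm{Px_i-\nu_l}\le r$.

Suppose that $\Delta\ge r$ and $\norm{z-\nu_l}\ge2\Delta$. Chebyshev's inequality in the direction $z-\nu_l$ gives
\begin{equation}\label{eq:cheb}
\big|\{i\in S_l:\norm{Px_i-z}\le\Delta\}\big|\le|S_l|/\Delta^2\le\varepsilon\alpha|S_l| .
\end{equation}

Sketch the vectors $Px_i$ and the members of $L$. Call $z\in L$ \emph{heavy} if at least $\alpha n/2$ of the $Px_i$ are within sketch distance $4r$ of it. A member of $L$ within $r$ of some $\nu_l$ is heavy. A member at distance at least $16r$ from every $\nu_l$ is not: by \eqref{eq:cheb} with $\Delta=8r$, it counts at most $2\varepsilon\alpha n$ points, outliers included.

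Heavy vectors within $16r$ of the same $\nu_l$ are at sketch distance at most $64r$. Those belonging to different $\nu_l$ are at distance at least $166r$, and so at sketch distance at least $83r$. A maximal set of heavy vectors with pairwise sketch distances above $64r$ thus contains exactly one vector $z_l$ for each $l$.

Let $T_l$ consist of the $i$ for which $Px_i$ is within sketch distance $34r$ of $z_l$. It contains all but an $\varepsilon$-fraction of $S_l$. Its members satisfy $\norm{Px_i-z_l}\le68r$, so the sets $T_l$ are disjoint. For $l'\ne l$ we have $\norm{z_l-\nu_{l'}}\ge182r$. Hence \eqref{eq:cheb} with $\Delta=68r$ gives $|T_l\setminus S_l|\le2\varepsilon\alpha n\le2\varepsilon|S_l|$.

An orthonormal basis for the span of $L$ costs $O(d^2/\alpha)\le O(nd)$. The sketches cost $\Ot(nd)$ if $\Pi P$ is computed first. The comparisons cost $\Ot(n/\alpha)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:cells}}\label{app:cells}
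\begin{proof}
Sketch the points into $\R^h$ and let $a=9\sqrt s$. For $j\in[J]$, partition the sketches by the grid of half-open cubes of side $Ja$, translated by $ja(1,\dots,1)$. The cells are found by sorting. A cube has diameter $Ja\sqrt h=18h^{3/2}\sqrt s$, which proves the first claim.

A core has diameter at most $4\sqrt s$. In each coordinate, its sketches therefore lie in an interval of length at most $8\sqrt s<a$. This interval contains at most one multiple of $a$, and each multiple of $a$ is a boundary value of exactly one grid. So at most $h=J/2$ of the grids split the core.
\end{proof}

\subsection{Subsampled Rounding}\label{app:round}
The procedure \textsc{Round} is given in Figure \ref{fig:round}. It stores only the sampled indices and their weights.

\begin{figure}[htb]
\algbox{
\textbf{Input:} A cell $U$ and weights $w$.
\begin{enumerate}
\item Let $q=\min\{1,C\beta\ln N\}$ for a sufficiently large constant $C$. Place each $i\in U$ in $U'$ independently with probability $q$. Let $\tilde M=I+q^{-1}\sum_{i\in U'}u_iu_i^T$.
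\item Let $\ell=\lceil128\ln N\rceil$ and $g(\tau)=\sum_{0\le j\le\ell/16}\binom{\ell}{j}\tau^j(1-\tau)^{\ell-j}$.
\end{enumerate}
\textbf{Output:} The map $z(x)=c+g(\tilde M^{-1})(x-c)$.}
\caption{\textsc{Round}}\label{fig:round}
\end{figure}

\subsubsection{Preliminaries}
\begin{fact}[Matrix Bernstein \cite{Tropp}]\label{fct:bern}
Let $Y_i$ be independent symmetric $d\times d$ matrices with mean zero, $\norm{Y_i}\le\delta$ and $\norm{\sum_i\mathbb E Y_i^2}\le\delta$. Then $\norm{\sum_iY_i}\ge1/2$ with probability at most $2d\,e^{-3/(28\delta)}$.
\end{fact}

The next lemma is used by both \textsc{Round} and \textsc{Oracle}. Its solver is randomized coordinate descent, whose analysis is due to Leventhal and Lewis \cite{LL}.

\begin{lemma}\label{lem:poly}
Let $G$ be a matrix with $d$ columns and $n'\le n$ rows, each of squared norm at most $\kappa=\Ot(1)$. Let $m'$ be $n'$ plus its number of nonzero entries, and let $A=I+G^TG$. Let $f$ be a polynomial of degree at most $\ell=\Ot(1)$ whose coefficients have absolute sum $2^{O(\ell)}$. Given $x\in\R^d$ and $\varepsilon\ge1/\poly(N)$, one can compute $f(A^{-1})x$ to within $\varepsilon\norm x$, with high probability, in expected time $\Ot(d+m')$.
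\end{lemma}

\begin{proof}
The case $n'=0$ is trivial. We first approximate $A^{-1}x$. Let $K=I+GG^T$, so that $A^{-1}x=x-G^TK^{-1}Gx$. The vector $\xi^*=K^{-1}Gx$ minimizes $\phi(\xi)=\frac12\xi^TK\xi-\xi^TGx$.

Start at $\xi=0$, and repeatedly minimize $\phi$ along a uniformly random coordinate while maintaining $x'=x-G^T\xi$. If $G_i$ is the $i$-th row, then $\partial_i\phi=\xi_i-G_ix'$. A step reads only that row, so it takes expected time $O(m'/n')$. It lowers $\phi$ by $(\partial_i\phi)^2/(2K_{ii})$, where $K_{ii}\le1+\kappa$.

Since $K\succeq I$, we have $\norm{\nabla\phi}^2\ge2(\phi(\xi)-\phi(\xi^*))$. So each step multiplies the expected gap $\phi(\xi)-\phi(\xi^*)$ by at most $1-1/(n'(1+\kappa))$. The initial gap is $\frac12x^T(I-A^{-1})x\le\norm x^2/2$. Moreover,
\[
\norm{x'-A^{-1}x}^2=\norm{G^T(\xi-\xi^*)}^2\le2\big(\phi(\xi)-\phi(\xi^*)\big).
\]
By Markov's inequality, $O(n'(1+\kappa)\log(N/\delta))$ steps give error at most $\delta\norm x$ with high probability.

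Apply this solver $\ell$ times in succession, with $\delta\le1/\ell$. Since $\norm{A^{-1}}\le1$, the $j$-th result has norm at most $(1+\delta)^j\norm x\le3\norm x$, and is within $3j\delta\norm x$ of $A^{-j}x$. Combine the results using the coefficients of $f$. It suffices to take $\delta=\varepsilon2^{-O(\ell)}$, for which $\log(1/\delta)=\Ot(1)$.
\end{proof}

\subsubsection{Proof}
\begin{proof}[Proof of Theorem \ref{thm:round}]
If $q=1$ then $\tilde M=M$. Otherwise, apply Fact \ref{fct:bern} to
\[
Y_i=\big(q^{-1}\mathbf 1[i\in U']-1\big)M^{-1/2}u_iu_i^TM^{-1/2}.
\]
By \eqref{eq:bounds} and $\sum_iu_iu_i^T\preceq M$, its hypotheses hold with $\delta=\beta/q=1/(C\ln N)$. So with high probability $M/2\preceq\tilde M\preceq2M$. This event does not depend on any cluster, and we assume that it holds.

For $\tau\in[0,1]$, $g(\tau)$ is the probability that a binomial variable with parameters $\ell,\tau$ is at most $\ell/16$. Hence $0\le g(\tau)\le1$. Markov's inequality gives $1-g(\tau)\le16\tau$. Hoeffding's inequality gives $g(\tau)\le e^{-\ell/128}\le1/N$ for $\tau\ge1/8$.

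Let $P=g(\tilde M^{-1})$, and let $w$ be roundable for $S$. The eigenvalues of $\tilde M$ are at least $1$, and at most $C_0k$ of them are at least $8$. Therefore
\[
\Tr P^2\le C_0k+d/N^2\le2C_0k,\qquad(I-P)^2\preceq I-P\preceq16\tilde M^{-1}\preceq32M^{-1}.
\]
Now write
\[
z(x_i)-\mu_S=P(x_i-\mu_S)-(I-P)(\mu_S-c).
\]
By roundability, the last term has squared norm at most $32C_0k$. By \eqref{eq:scatter},
\[
\sum_{i\in S}\norm{P(x_i-\mu_S)}^2\le2s\Tr P^2\le4sC_0k .
\]
So at most $s/4$ indices of $S$ have $\norm{P(x_i-\mu_S)}^2>16C_0k$. By Fact \ref{fct:core}, at least $s/4$ indices of $S^\circ$ remain, and they satisfy $\norm{z(x_i)-\mu_S}\le(4+\sqrt{32})\sqrt{C_0k}\le\rho$.

For the second claim, apply Lemma \ref{lem:poly} to the rows $u_i/\sqrt q$, $i\in U'$. Their squared norms are at most $\beta/q\le\max\{\beta,1\}=\Ot(1)$. The expected value of $m'$ is $qm_U=\Ot(m/k)$. The coefficients of $g$ have absolute sum at most $3^\ell$. Since $\norm{x_i-c}\le R$ and $\rho\ge1$, accuracy $\varepsilon=1/R$ suffices.
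\end{proof}

\subsection{Proof of Lemma \ref{lem:oracle}}\label{app:oracle}

\subsubsection{Preliminaries}
Let $F(\tau)=(1+(4\tau)^p)^{-1/2}$, so that $X=F(M^{-1})^2$.

\begin{fact}[{\cite[Theorem 8.2]{Tref}}]\label{fct:ellipse}
Let $\varrho>1$. Suppose that a function is analytic and bounded by $V$ inside the ellipse with foci $\pm1$ and semi-minor axis $(\varrho-1/\varrho)/2$. Then its Chebyshev interpolant of degree $\ell$ has error at most $4V\varrho^{-\ell}/(\varrho-1)$ on $[-1,1]$.
\end{fact}

\begin{lemma}\label{lem:F}
For $1/\poly(N)\le\varepsilon\le1$, one can compute in time $\Ot(1)$ a polynomial $f$ of degree at most $\ell=O(\log^2N)$ with $|f-F|\le\varepsilon$ on $[-1,1]$. Its coefficients have absolute sum $2^{O(\ell)}$.
\end{lemma}

\begin{proof}
Let $\tau$ be a complex number with $|\mathrm{Im}\,\tau|\le1/(16p)$. If $|\tau|\le1/8$, then $|(4\tau)^p|\le1/2$. Otherwise, the angle between $\tau$ and the real axis has sine at most $1/(2p)$, so it is at most $\pi/(4p)$. As $p$ is even, $(4\tau)^p$ then has nonnegative real part. In both cases $\mathrm{Re}(1+(4\tau)^p)\ge1/2$. Hence $F$ is analytic and bounded by $\sqrt2$ on this strip.

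The strip contains the ellipse for $\varrho=1+1/(16p)$. By Fact \ref{fct:ellipse}, the interpolant of degree $\ell=O(p\log(p/\varepsilon))$ has error at most $\varepsilon$. It is bounded by $2$ on $[-1,1]$, so its Chebyshev coefficients are at most $4$ in absolute value. The coefficients of the $j$-th Chebyshev polynomial have absolute sum at most $3^j$, which gives the last claim.
\end{proof}

\subsubsection{Proof}
\begin{proof}[Proof of Lemma \ref{lem:oracle}]
Let $G$ have rows $u_i$, $i\in U$, and let $D=[\,I\ \ G^T\,]$, so that $DD^T=M$. The vector $v_i'=D^TM^{-1}F(M^{-1})u_i$ satisfies
\[
\norm{v_i'}^2=u_i^TM^{-1}Xu_i=\norm{v_i}^2 .
\]
\textsc{Oracle} draws a fresh sketching matrix $\Pi$ with $d+|U|$ columns. For a row $\pi^T$ of $\Pi$,
\[
\pi^Tv_i'=\big\langle M^{-1}F(M^{-1})D\pi,\;u_i\big\rangle .
\]
The first vector in this inner product does not depend on $i$. We approximate it by applying Lemma \ref{lem:poly} to $D\pi$ and the polynomial $\tau f(\tau)$, with $f$ from Lemma \ref{lem:F}. That lemma applies because $\norm{u_i}^2\le\beta=\Ot(1)$. We then take the inner products with all the $u_i$. Over the $O(\log N)$ rows of $\Pi$, the expected time is $\Ot(m_U+d)$.

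The norms of $D\pi$ and $u_i$ are at most $\poly(N)$, and $\theta\ge1/n$. With $\varepsilon=1/\poly(N)$ small enough, each $\Pi v_i'$ is therefore computed to within $\sqrt\theta/20$. By Fact \ref{fct:jl}, with high probability the norms $\hat r_i$ of the computed vectors satisfy
\[
\big|\hat r_i-\norm{v_i}\big|\le\frac{\norm{v_i}+\sqrt\theta}{20}\qquad\text{for all }i\in U.
\]
\textsc{Oracle} returns $B=\{i:\hat r_i\ge1.2\sqrt\theta\}$. If $\norm{v_i}^2\ge2\theta$, then $\hat r_i\ge(0.95\sqrt2-0.05)\sqrt\theta>1.2\sqrt\theta$. If $\norm{v_i}^2<\theta$, then $\hat r_i<1.1\sqrt\theta$. Hence $B$ is a radial cut.
\end{proof}

\end{document}
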